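\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\seq}{\subseteq}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\abar}{\bar a}
\newcommand{\rbar}{\bar r}
\newcommand{\wbar}{\bar w}
\newcommand{\xbar}{\bar x}
\newcommand{\zbar}{\bar z}

\title[O-minimal expansions of $(\Q,+,<,0)$]{There are proper o-minimal expansions of the ordered group of rationals}
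\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $(\Q,+,<,0)$ has an o-minimal expansion which defines a real closed field. The group can be replaced by any nontrivial countable divisible subgroup of $\R$, and the field can be any countable real closed subfield of $\R$. We also show that every countable family of restricted analytic functions can be built into a dp-minimal expansion of $(\Z,+,0)$.
\end{abstract}

\maketitle

\section{Introduction}

An expansion of a first-order structure is \emph{proper} if it defines a set which the original structure does not. Here parameters are allowed, and we write \emph{$0$-definable} when they are not. An expansion of a dense linear order is \emph{o-minimal} if each definable subset of its universe is a finite union of points and intervals. Our main result is as follows.

\begin{theorem}\label{thm:Q}
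The ordered group $(\Q,+,<,0)$ has a proper o-minimal expansion. In fact, there are binary operations $\oplus$ and $\otimes$ on $\Q\cap(0,1)$, making this interval a copy of the ordered field of real algebraic numbers, such that $(\Q,+,<,0,\oplus,\otimes)$ is o-minimal.
\end{theorem}

The background to this theorem is the rigidity of the ordered group of integers. Conant \cite{Co} proved that no structure lies strictly between $(\Z,+,0)$ and $(\Z,+,<,0)$. In the other direction, $(\Z,+,<,0)$ has no proper dp-minimal expansion \cite{ADHMS}, and not even a proper strong expansion \cite{DG}. It is observed in \cite{Co} that the first of these results fails for $\Q$, because one can name the ordering on a bounded interval. The same paper poses the problem of classifying the dp-minimal expansions of $(\Z,+,0)$. We consider two questions about how much geometry these small groups can carry.

\begin{question}\label{ques}$~$
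\begin{enumerate}[$(a)$]
\item Does $(\Q,+,<,0)$ have a proper o-minimal expansion?
\item Which o-minimal structures on $\R$ can be built into a dp-minimal expansion of $(\Z,+,0)$?
\end{enumerate}
\end{question}

Question \ref{ques}$(a)$ is over thirty years old and is usually credited to Poizat. The earlier results that we know of are all restrictions on a possible example. Laskowski and Steinhorn \cite{LS} showed that an o-minimal expansion of an archimedean ordered group embeds elementarily in an o-minimal expansion of $(\R,+,<,0)$, and defines a real closed field unless it is semilinear. So a proper o-minimal expansion of $(\Q,+,<,0)$ must define such a field. The field addition cannot be $+$, since a real closed field has infinite dimension over $\Q$. It then follows from the growth dichotomy of Miller and Starchenko \cite{MS} that every definable unary function is asymptotically affine at infinity.

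Theorem \ref{thm:Q} answers Question \ref{ques}$(a)$. It is a special case of a result in which both the group and the field are prescribed in advance. Given a set $F$ of restricted analytic functions, let $\R_F$ be the expansion of the ordered real field by the members of $F$.

\begin{theorem}\label{thm:div}
Let $\Gamma$ be a countable divisible subgroup of $\R$ containing $1$. Let $F$ be a countable set of restricted analytic functions, and let $K$ be a countable elementary substructure of $\R_F$. Then there is an increasing bijection $\iota\colon\Gamma\cap(0,1)\to K$ such that the expansion of $(\Gamma,+,<,0)$ by the sets $\iota^{-1}(X)$, for all $X\seq K^n$ definable in $K$, is o-minimal.
\end{theorem}

We turn to Question \ref{ques}$(b)$. Dp-minimal expansions of $(\Z,+,0)$ by valuations were found by Alouf and d'Elb\'ee \cite{AdE} and Clausen \cite{Cl}. Tran and Walsberg \cite{TW} showed that the cyclic order induced by $n\mapsto n\alpha\in\R/\Z$, for irrational $\alpha$, gives another one. Alouf \cite{Al} proved that such a cyclic order is definable in every dp-minimal expansion with $G^{00}\neq G^0$. Walsberg \cite{Wa} attached an o-minimal completion to each dp-minimal expansion of such a cyclic order. He also used the Mordell--Lang theorem, for the circle and for elliptic curves, to find examples whose completions define the real field. Those completions are semialgebraic. The next theorem shows that no algebraic group is needed, and that arbitrary restricted analytic functions occur. We write $\{t\}$ for the fractional part of $t$.

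\begin{theorem}\label{thm:Z}
Let $\alpha\in\R$ be irrational and let $F$ be a countable set of restricted analytic functions. Then there is an injection $\iota\colon\Z\setminus\{0\}\to\R$, with dense image, such that:
\begin{enumerate}[$(i)$]
\item $\iota(m)<\iota(n)$ if and only if $\{m\alpha\}<\{n\alpha\}$, and
\item the expansion of $(\Z,+,0)$ by the sets $\iota^{-1}(X)$, for all $X\seq\R^n$ which are $0$-definable in $\R_F$, is dp-minimal.
\end{enumerate}
\end{theorem}

Since $\iota$ has dense image, each $f\in F$ can be recovered from the pullback of the region below its graph. So a full list of the dp-minimal expansions of $(\Z,+,0)$ would have to account for every restricted analytic function. We do not attempt such a list.

Theorem \ref{thm:div} has the following consequences.

\begin{corollary}\label{cor}$~$
\begin{enumerate}[$(a)$]
\item A nontrivial countable archimedean ordered abelian group has an o-minimal expansion defining an infinite field if and only if it is divisible.
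\item There are $2^{\aleph_0}$ o-minimal expansions of $(\Q,+,<,0)$, no two of which have a common o-minimal expansion.
\item Some o-minimal expansion of the field of real algebraic numbers defines a group isomorphic to $\Q/\Z$.
\end{enumerate}
\end{corollary}

Our proofs use analyticity in an essential way, and leave the following open.

\begin{question}
Do Theorems \ref{thm:div} and \ref{thm:Z} hold with $\R_F$ replaced by an arbitrary o-minimal expansion of the real field in a countable language?
\end{question}

Here is an outline of the argument. We pull the real field back along an analytic diffeomorphism $g$ of $[0,1]$, and combine it with ordinary addition. We do not name the function $g$ itself. The resulting structure, defined in Section \ref{sec:def}, is o-minimal for every $g$. In Section \ref{sec:normal} we deduce from a theorem of Gabrielov \cite{Ga} that its definable sets are projections of solution sets of certain systems. These systems involve the unknowns only through linear equations and through the values of $g$ and its derivatives. So a solution can be moved to a nearby rational point, provided that we perturb $g$ so that these values move along with it. In Section \ref{sec:move} we do this for all systems in turn, which makes $\Q\cap[0,1]$ an elementary substructure. In Section \ref{sec:generic} we show that a generic $g$ satisfies a Mordell--Lang condition, which gives dp-minimality over $\Z$. The theorems above are deduced in Section \ref{sec:proof}.

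The construction of analytic functions with prescribed behavior on countable sets goes back to St\"ackel \cite{St} and Franklin \cite{Fr}. We combine it with Robinson's finite forcing. Generic functions have been used to build o-minimal structures before, for example by Le Gal \cite{LG}. The passage from a Mordell--Lang condition to quantifier elimination and dp-minimality follows the pattern of G\"unayd\i n and Hieronymi \cite{GH} and Walsberg \cite{Wa}.

\section{Definitions and reformulation of the main results}\label{sec:def}

Let $I=[0,1]$. A \emph{restricted analytic function} is a function $I^n\to\R$ which extends to a real analytic function on a neighborhood of $I^n$. In the structure $\R_F$, each $f\in F$ is extended by $0$ outside its cube. When $F$ consists of all restricted analytic functions, we write $\Ran$.

\begin{fact}[\cite{vdD}, \cite{vdDM}]\label{fact:an}
The structure $\Ran$ is o-minimal. Every set definable in it is a finite union of analytic submanifolds.
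\end{fact}

\begin{definition}
Let $\Phi$ be a set of restricted analytic functions.
\begin{enumerate}
\item Let $A(\Phi)$ be the smallest family of functions on the cubes $I^n$ which contains $\Phi$, the constants $0$ and $1$, and the coordinate functions, and is closed under sums, differences, products, partial derivatives, and substitutions of variables $\varphi\mapsto\varphi(u_{i_1},\ldots,u_{i_l})$.
\item A subset of $I^n$ is \textbf{$\Phi$-semianalytic} if it is a finite union of sets, each defined by finitely many conditions $\varphi=0$ and $\varphi>0$ with $\varphi\in A(\Phi)$.
\item A subset of $I^n$ is \textbf{$\Phi$-subanalytic} if it is the coordinate projection of a $\Phi$-semianalytic subset of some $I^{n+m}$.
\end{enumerate}
\end{definition}

\begin{fact}[Gabrielov \cite{Ga}]\label{fact:gab}
If $Y\seq I^n$ is $\Phi$-subanalytic, then so is $I^n\setminus Y$.
\end{fact}

For the rest of the paper, fix a countable set $F$ of restricted analytic functions and a countable elementary substructure $K$ of $\R_F$. We add to $F$ the constant functions with values in $K$. Then $K$ is still an elementary substructure, and every set definable in $\R_F$ over $K$ is $0$-definable. We also fix a countable dense subgroup $\Gamma$ of $\R$ containing $1$, and set
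$$
J=\Gamma\cap I.
$$
A \emph{$\Gamma$-affine subspace} of $\R^n$ is a nonempty set defined by finitely many equations $\rbar\cdot\xbar=\gamma$, with $\rbar\in\Z^n$ and $\gamma\in\Gamma$. By Gaussian elimination, a coordinate projection of a $\Gamma$-affine subspace is $\Gamma$-affine.

Let $E$ be the Banach space of real power series $g=\sum_n c_nx^n$ for which $\|g\|=\sum_n|c_n|2^n$ is finite. It contains the polynomials. For each $k$, the map $g\mapsto g^{(k)}|_I$ is continuous from $E$ to $C(I)$. Set
$$
\cG=\{g\in E: g(0)=0,\ g(1)=1,\ g'>0\text{ on }I\}.
$$
This is a nonempty open subset of a closed affine subspace of $E$. Each $g\in\cG$ is an increasing bijection of $I$, whose inverse is restricted analytic. We apply $g$ to tuples coordinatewise.

\begin{definition}
Fix $g\in\cG$.
\begin{enumerate}
\item Let $\Phi_g=F\cup\{H_g\}$, where $H_g$ is the restricted analytic function
$$
H_g(u,v)=g\left(\frac{g^{-1}(u)+g^{-1}(v)}{2}\right).
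$$
\item Let $\cI_g$ be the structure with universe $I$ whose basic relations are the sets $g^{-1}(Y)$, for all $\Phi_g$-subanalytic sets $Y$.
\item Let $\iota_g=\theta\circ g\colon(0,1)\to\R$, where $\theta\colon(0,1)\to\R$ is the increasing bijection $\theta(u)=(2u-1)/(u(1-u))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:basic}
Fix $g\in\cG$.
\begin{enumerate}[$(a)$]
\item Every $0$-definable set in $\cI_g$ is a basic relation, and is definable in $\Ran$.
\item The ordering, the points $0$ and $1$, and the relations $x+y=z$ and $x+y=z+1$ are $0$-definable in $\cI_g$.
\item If $L\seq\R^n$ is $\Gamma$-affine, then $L\cap I^n$ is definable in $\cI_g$ over $J$.
\item If $X\seq\R^n$ is $0$-definable in $\R_F$, then $\iota_g^{-1}(X)$ is $0$-definable in $\cI_g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. The $\Phi_g$-subanalytic sets include the diagonals. They are closed under finite unions and intersections, products, permutations of coordinates, and projections. By Fact \ref{fact:gab} they are also closed under complements. These sets and $g|_I$ are definable in $\Ran$.

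Part $(b)$. The ordering and the two endpoints are preserved by $g$. The pullback of the graph of $H_g$ is the graph of the midpoint operation $(x,y)\mapsto(x+y)/2$. Now $x+y=z$ says that the pairs $(x,y)$ and $(z,0)$ have the same midpoint, and $x+y=z+1$ says this of $(x,y)$ and $(z,1)$.

Part $(c)$. An equation $\rbar\cdot\xbar=\gamma$ can be rewritten as an equality of two finite sums whose terms are variables or elements of $J$. By $(b)$, the integer and fractional parts of such a sum can be computed definably, one term at a time.

Part $(d)$. After clearing denominators, the pullbacks under $\theta$ of the ordering and of the graphs of the field operations are defined by polynomial conditions with integer coefficients. For $f\in F$, the pullback of the graph of $f$ on its cube is the set of $(\bar u,v)$ such that, for some $\bar t$ in the cube,
$$
2u_i-1=t_iu_i(1-u_i)\ \text{ for all $i$,}\qquad 2v-1=f(\bar t)\,v(1-v).
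$$
This set is $\Phi_g$-subanalytic. So $\iota_g^{-1}$ carries $\R_F$ onto a structure which is $0$-definable in $\cI_g$.
\end{proof}

Recall (see \cite[Chapter 4]{Si}) that a structure is \emph{dp-minimal} if there are no formulas $\varphi(x,\bar y)$ and $\psi(x,\zbar)$, with $x$ a single variable, having the following property. For every $n$ there are parameters $\bar b_1,\ldots,\bar b_n,\bar c_1,\ldots,\bar c_n$ such that, for all $i,j\leq n$, some element satisfies $\varphi(x,\bar b_{i'})$ exactly for $i'=i$, and satisfies $\psi(x,\bar c_{j'})$ exactly for $j'=j$.

Let $\cJ_g$ be the substructure of $\cI_g$ with universe $J$. The results of the introduction will follow from the next statement.

\begin{theorem}\label{thm:main}$~$
\begin{enumerate}[$(a)$]
\item If $\Gamma$ is divisible, then there is $g\in\cG$ such that $\cJ_g$ is an elementary substructure of $\cI_g$ and $g(J)=K\cap I$.
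\item If $\Gamma/m\Gamma$ is finite for all $m>0$, then there is $g\in\cG$ such that $\cJ_g$ is dp-minimal.
\end{enumerate}
\end{theorem}

\section{A normal form for definable sets}\label{sec:normal}

In this section we describe the definable sets of $\cI_g$ by a countable list of data which does not depend on $g$. For $g\in E$ and $z\in I$, let
$$
j^kg(z)=(g(z),g'(z),\ldots,g^{(k)}(z))\in\R^{k+1}
$$
be the $k$-jet of $g$ at $z$. For $\zbar\in I^N$, let $j^kg(\zbar)=(j^kg(z_1),\ldots,j^kg(z_N))$.

\begin{definition}
A \textbf{system} is a triple $\sigma=(L,k,S)$, where $L$ is a $\Gamma$-affine subspace of some $\R^N$, $k\in\N$, and $S\seq(\R^{k+1})^N$ is $0$-definable in $\R_F$. Its set of \textbf{solutions} for $g\in\cG$ is
$$
\Sol_g(\sigma)=\{\zbar\in L\cap I^N: j^kg(\zbar)\in S\}.
$$
\end{definition}

There are only countably many systems. Note that the set $S$ constrains the jets of $g$ at $\zbar$, but does not mention the point $\zbar$ itself.

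\begin{proposition}\label{prop:normal}
Fix $g\in\cG$. If $X\seq I^n$ is definable in $\cI_g$ over $J$, then there is a system $\sigma$ such that $X$ is the projection of $\Sol_g(\sigma)$ to the first $n$ coordinates.
\end{proposition}
\begin{proof}
For $m>0$, let $B_m$ be the $\Q$-algebra of functions on $I^m$ generated by:
\begin{enumerate}[$(i)$]
\item the functions $g^{(k)}((x_i+x_j)/2)$, for $k\geq0$ and $i,j\leq m$ (possibly equal),
\item the functions $1/g'(x_i)$, for $i\leq m$, and
\item the functions $f(g(x_{i_1}),\ldots,g(x_{i_l}))$, where $f$ is a member of $F$ or an iterated partial derivative of one.
\end{enumerate}
By the chain rule, $B_m$ is closed under each $\partial/\partial x_i$.

We claim that $\varphi\circ g\in B_m$ for every $\varphi\in A(\Phi_g)$ with domain $I^m$. This holds for the constants $0$ and $1$, the coordinate functions, and the members of $F$. It holds for $H_g$ because $H_g(g(x_1),g(x_2))=g((x_1+x_2)/2)$. It is clearly preserved by the ring operations and by substitutions of variables. It is preserved by partial derivatives because
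$$
\frac{\partial\varphi}{\partial u_i}\circ g=\frac{1}{g'(x_i)}\cdot\frac{\partial(\varphi\circ g)}{\partial x_i}.
$$
This proves the claim.

By Lemma \ref{lem:basic}$(a)$, there are a $\Phi_g$-semianalytic set $Y\seq I^m$ and a tuple $\abar$ from $J$ such that
$$
X=\{\xbar\in I^n: g(\xbar,\abar,\bar y)\in Y\text{ for some tuple $\bar y$ from $I$}\}.
$$
By the claim, $g^{-1}(Y)$ is defined by a Boolean combination of sign conditions on finitely many members of $B_m$. Let $\zbar$ consist of the variables $x_1,\ldots,x_m$, followed by new variables $z_{ij}$ for $i,j\leq m$. Let $L$ be defined by the equations $2z_{ij}=x_i+x_j$, together with the equations setting the parameter coordinates equal to $\abar$.

The partial derivatives of members of $F$ are $0$-definable in $\R_F$. So, for large enough $k$, each of our finitely many members of $B_m$ is given on $L\cap I^N$ by a $0$-definable function of $j^kg(\zbar)$. The sign conditions therefore take the form $j^kg(\zbar)\in S$, with $S$ $0$-definable in $\R_F$. The system $(L,k,S)$ is as required.
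\end{proof}

Both choices of $g$ below rely on classical Hermite interpolation.

\begin{fact}\label{fact:hermite}
Given distinct $t_1,\ldots,t_s\in\R$ and $w_1,\ldots,w_s\in\R^{k+1}$, there is a unique polynomial $q$ of degree less than $s(k+1)$ such that $j^kq(t_i)=w_i$ for all $i$. Its coefficients depend continuously on $(\bar t,\wbar)$.
\end{fact}

\section{Moving solutions into a divisible group}\label{sec:move}

Throughout this section, $\Gamma$ is divisible. We prove Theorem \ref{thm:main}$(a)$.

\begin{lemma}\label{lem:dense}$~$
\begin{enumerate}[$(a)$]
\item If $L\seq\R^N$ is $\Gamma$-affine, then $L\cap\Gamma^N$ is dense in $L$.
\item If $S\seq\R^N$ is $0$-definable in $\R_F$, then $S\cap K^N$ is dense in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. Since $\Gamma$ is a $\Q$-subspace of $\R$, there is a $\Q$-linear retraction $\R\to\Gamma$. Applied coordinatewise to a point of $L$, it gives a point $\abar\in L\cap\Gamma^N$. The vector space $L-\abar$ has a basis of integer vectors, and their linear combinations with coefficients in $\Gamma$ are dense in it.

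Part $(b)$. If $S$ meets an open box with rational corners, then the intersection has a point in $K^N$, because $K$ is an elementary substructure.
\end{proof}

\begin{definition}
A \textbf{condition} is a subset of $\cG$ of the form
$$
C(g,P,k,\epsilon)=\{h\in E:\|h-g\|<\epsilon\text{ and }j^kh(p)=j^kg(p)\text{ for all }p\in P\},
$$
where $g\in\cG$, $k\in\N$, $\epsilon>0$, $P$ is a finite subset of $J$ containing $0$ and $1$, and $j^kg(p)\in K^{k+1}$ for all $p\in P$.
\end{definition}

Given $g$, $P$, and $k$ as in this definition, the set $C(g,P,k,\epsilon)$ is contained in $\cG$ for all small $\epsilon$. So conditions exist: take $g(x)=x$, $P=\{0,1\}$, and $k=0$. By decreasing $\epsilon$, we also see that every condition contains the closures of conditions of arbitrarily small diameter.

The next lemma is the main step.

\begin{lemma}\label{lem:move}
Let $C$ be a condition and $\sigma=(L,k,S)$ a system, with $L\seq\R^N$. Suppose $\Sol_g(\sigma)\neq\emptyset$ for some $g\in C$. Then there are a condition $C'\seq C$ and a point $\zbar'\in J^N$ such that, for all $h\in C'$, we have $\zbar'\in\Sol_h(\sigma)$ and $j^kh(\zbar')$ has entries in $K$.
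\end{lemma}
\begin{proof}
Let $C=C(g_0,P,k_0,\epsilon)$. We may increase $k$, placing no constraint on the additional derivatives. For each $p\in P$, we may also add a coordinate which is constantly $p$ on $L$, placing no constraint on its jet. So assume that $k\geq k_0$ and that each $p\in P$ is the value of a coordinate which is constant on $L$.

Fix $\zbar\in\Sol_g(\sigma)$, and set $\wbar=j^kg(\zbar)\in S$. Define
$$
L'=\{\xbar\in L: x_i=x_j\text{ whenever }z_i=z_j\}.
$$
Let $S'$ be the set of $\bar v\in S$ such that:
\begin{enumerate}[$(i)$]
\item $v_i=v_j$ whenever $z_i=z_j$, and
\item whenever $z_i\in P$, the first $k_0+1$ entries of $v_i$ are $j^{k_0}g_0(z_i)$.
\end{enumerate}
Then $L'$ is $\Gamma$-affine and contains $\zbar$. The set $S'$ contains $\wbar$, and it is $0$-definable because the jets in $(ii)$ have entries in $K$. By Lemma \ref{lem:dense}, we can choose $\zbar'\in L'$ with entries in $\Gamma$, and $\wbar'\in S'$ with entries in $K$, as close as we like to $\zbar$ and $\wbar$.

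If $z_i\in P$, then $z'_i=z_i$. Otherwise $z_i\in(0,1)$. So when $\zbar'$ is close to $\zbar$, we have $\zbar'\in J^N$, and $z'_i=z'_j$ holds exactly when $z_i=z_j$. By $(i)$, Fact \ref{fact:hermite} applies to the distinct coordinates of $\zbar'$. It gives a polynomial $q$ such that
$$
j^kq(z'_i)=w'_i-j^kg(z'_i)\qquad\text{for all }i\leq N.
$$
As $(\zbar',\wbar')$ tends to $(\zbar,\wbar)$, the nodes tend to distinct limits and the right-hand sides tend to $0$. The degree of $q$ is bounded, so $\|q\|$ tends to $0$. We may therefore assume that $g_1=g+q$ satisfies $\|g_1-g_0\|<\epsilon$.

We have $j^kg_1(\zbar')=\wbar'$. By $(ii)$, the $k_0$-jets of $g_1$ and $g_0$ agree on $P$, and so $g_1\in C$. Let $P'=\{z'_1,\ldots,z'_N\}$, which contains $P$. For small $\epsilon'$, the set $C'=C(g_1,P',k,\epsilon')$ is a condition contained in $C$. Every $h\in C'$ satisfies $j^kh(\zbar')=\wbar'\in S$, as required.
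\end{proof}

\begin{proposition}\label{prop:closed}
There is $g\in\cG$ with the following property. For every system $\sigma=(L,k,S)$ with $\Sol_g(\sigma)\neq\emptyset$, there is $\zbar\in\Sol_g(\sigma)$ such that $\zbar$ has entries in $J$ and $j^kg(\zbar)$ has entries in $K$.
\end{proposition}
\begin{proof}
List the systems as $\sigma_0,\sigma_1,\ldots$, and let $C_0$ be any condition. Suppose $C_n$ is given. If $\sigma_n$ has a solution for some member of $C_n$, let $C'_n\seq C_n$ be given by Lemma \ref{lem:move}. Otherwise let $C'_n=C_n$. Let $C_{n+1}$ be a condition of diameter at most $2^{-n}$ whose closure is contained in $C'_n$.

Since $E$ is complete, some $g$ lies in every $C_n$. Suppose $\Sol_g(\sigma_n)\neq\emptyset$. As $g\in C_n$, Lemma \ref{lem:move} was applied at stage $n$. As $g\in C'_n$, the point provided by that lemma is the desired solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(a)$]
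Let $g$ be as in Proposition \ref{prop:closed}. Suppose $X\seq I$ is nonempty and definable in $\cI_g$ over $J$. By Proposition \ref{prop:normal}, $X$ is a coordinate projection of some $\Sol_g(\sigma)$. This solution set is nonempty, so it has a point with entries in $J$. Hence $X$ meets $J$. By the Tarski--Vaught test, $\cJ_g$ is an elementary substructure of $\cI_g$.

For $\gamma\in J$, the system $(\{\gamma\},0,\R)$ has the unique solution $\gamma$, and so $g(\gamma)\in K$. For $c\in K\cap I$, the system $(\R,0,\{c\})$ has the unique solution $g^{-1}(c)$, and so $g^{-1}(c)\in J$. Thus $g(J)=K\cap I$.
\end{proof}

\section{Generic functions and dp-minimality}\label{sec:generic}

We now drop the assumption that $\Gamma$ is divisible, and prove Theorem \ref{thm:main}$(b)$. Lemma \ref{lem:dense}$(a)$ is no longer available. Instead we choose $g$ so that points of $\Gamma$ solve a system only when they do so stably. Call a subset of $I^n$ \emph{flat} (for $g$) if it is definable in $\cI_g$ over $J$ and is relatively open in $L\cap I^n$ for some $\Gamma$-affine subspace $L$.

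\begin{proposition}\label{prop:ML}
There is $g\in\cG$ with the following property. For every $X\seq I^n$ definable in $\cI_g$ over $J$, there are flat sets $X_1,\ldots,X_s\seq X$ such that $X\cap J^n\seq X_1\cup\ldots\cup X_s$.
\end{proposition}
\begin{proof}
Fix a system $\sigma=(L,k,S)$, with $L\seq\R^N$, and the projection $\pi\colon\R^N\to\R^n$ to the first $n\leq N$ coordinates. Partition $L\cap I^N$ into finitely many \emph{pieces}, according to which of the equations
$$
z_i=z_j,\qquad z_i=0,\qquad z_i=1
$$
hold. A nonempty piece $U$ is an open subset of the $\Gamma$-affine subspace $L_U\seq L$ cut out by the equations true on $U$.

Let $W_U$ be the affine space of all $\wbar\in(\R^{k+1})^N$ such that $w_i=w_j$ whenever $z_i=z_j$ on $U$, and the first entry of $w_i$ is $e$ whenever $z_i=e\in\{0,1\}$ on $U$. For every $g\in\cG$, the map $j^kg$ sends $U$ into $W_U$. By Fact \ref{fact:an}, we may fix a decomposition of $S\cap W_U$ into finitely many analytic submanifolds of $W_U$. For $\abar\in J^n$, let $U_{\abar}=U\cap\pi^{-1}(\abar)$. If nonempty, this is an open subset of an affine space.

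\medskip
\noindent\textit{Claim}: Let $\Sigma$ be one of these submanifolds. The set of $g\in\cG$ for which $j^kg\colon U_{\abar}\to W_U$ is transverse to $\Sigma$ is comeager in $\cG$.

\smallskip
\noindent\textit{Proof}: Both $U_{\abar}$ and $\Sigma$ are countable unions of compact sets. So fix compact sets $D\seq U_{\abar}$ and $D'\seq\Sigma$. Let $O$ be the set of $g\in\cG$ for which transversality holds at every $\zbar\in D$ with $j^kg(\zbar)\in D'$. It suffices to show that $O$ is open and dense.

Convergence in $E$ implies uniform convergence on $I$ of every derivative. So the pairs $(g,\zbar)\in\cG\times D$ such that $j^kg(\zbar)\in D'$ and transversality fails at $\zbar$ form a closed set. Since $D$ is compact, $O$ is open.

For density, fix $g\in\cG$. Let $V$ be the space of polynomials of degree less than $(N+2)(k+1)$ which vanish at $0$ and $1$. By Fact \ref{fact:hermite}, for each $\zbar\in U$ the affine map $q\mapsto j^k(g+q)(\zbar)$ sends $V$ onto $W_U$. Hence
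$$
V\times U_{\abar}\to W_U,\qquad (q,\zbar)\mapsto j^k(g+q)(\zbar)
$$
is a smooth submersion. By the parametric transversality theorem \cite[Chapter 2, \S3]{GP}, the restriction of $j^k(g+q)$ to $U_{\abar}$ is transverse to $\Sigma$ for almost every $q\in V$. In particular, $g+q\in O$ for arbitrarily small $q$.\hfill$\dashv$
\medskip

There are countably many choices of $\sigma$, $n$, $U$, $\Sigma$, and $\abar$. By the Baire category theorem, some $g\in\cG$ satisfies all of the resulting transversality requirements. We show that this $g$ works.

Let $X\seq I^n$ be definable over $J$. By Proposition \ref{prop:normal}, $X=\pi(\Sol_g(\sigma))$ for some system $\sigma$. For each piece $U$, let $X_U$ be the interior of $X\cap\pi(L_U)$ relative to $\pi(L_U)\cap I^n$. By Lemma \ref{lem:basic}$(b,c)$, this set is flat.

Fix $\abar\in X\cap J^n$. There are a piece $U$, a submanifold $\Sigma\seq S\cap W_U$ from our decomposition, and a point $\zbar\in U_{\abar}$ with $j^kg(\zbar)\in\Sigma$. Near $j^kg(\zbar)$, write $\Sigma$ as the zero set of a submersion $\psi$ from an open subset of $W_U$ to some $\R^c$. By transversality, the restriction of $\psi\circ j^kg$ to the fiber $U_{\abar}$ is a submersion at $\zbar$. Therefore the map
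$$
(\pi,\ \psi\circ j^kg),
$$
from a neighborhood of $\zbar$ in $U$ to $\pi(L_U)\times\R^c$, is a submersion at $\zbar$. Its image contains a neighborhood of $(\abar,0)$. So every point of $\pi(L_U)$ close to $\abar$ is the projection of a solution of $\sigma$, and thus lies in $X$. Hence $\abar\in X_U$.
\end{proof}

For the rest of this section, assume $\Gamma/m\Gamma$ is finite for all $m>0$, and fix $g$ as in Proposition \ref{prop:ML}. Call a subset of $J^n$ \emph{special} if it is a finite union of sets $C\cap X$, where $C$ is a coset of some $(m\Gamma)^n$ in $\Gamma^n$, with $m>0$, and $X\seq I^n$ is definable in $\cI_g$ over $J$.

\begin{proposition}\label{prop:QE}
Every set definable in $\cJ_g$ is special.
\end{proposition}
\begin{proof}
Since each $m\Gamma$ has finite index, the special subsets of $J^n$ form a Boolean algebra. Special sets include the singletons, the diagonals, and the basic relations of $\cJ_g$. They are closed under products and permutations of coordinates. It remains to show that they are closed under the projection $\pi\colon J^{n+1}\to J^n$ which forgets the last coordinate.

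By Proposition \ref{prop:ML}, it suffices to consider a set $C\cap X$ in which $X$ is flat. Say $X$ is relatively open in $L\cap I^{n+1}$, and $C=C_0\times(c+m\Gamma)$. We also write $\pi(X)$ for the projection of $X$ to $I^n$, which is definable in $\cI_g$ over $J$.

Suppose first that the last variable does not occur in the equations of $L$. Then each nonempty fiber of $X$ over $I^n$ is relatively open in $I$, and so meets the dense set $c+m\Gamma$. Hence $\pi(C\cap X)=C_0\cap\pi(X)$.

Otherwise $L$ satisfies an equation $\rbar\cdot\xbar+ly=\gamma$ with $l>0$. For $\xbar\in\pi(X)$ there is exactly one $y$ with $(\xbar,y)\in X$, namely $y=(\gamma-\rbar\cdot\xbar)/l$. Therefore
$$
\pi(C\cap X)=\{\xbar\in C_0\cap\pi(X):\gamma-\rbar\cdot\xbar\in lc+lm\Gamma\}.
$$
The last requirement defines a union of cosets of $(lm\Gamma)^n$ in $\Gamma^n$. So this set is special.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(b)$]
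Fix formulas $\varphi(x,\bar y)$ and $\psi(x,\zbar)$ of $\cJ_g$, with $x$ a single variable. By Proposition \ref{prop:QE}, both define special sets, and we may use a single modulus $m$ for all of the cosets involved. By o-minimality of $\Ran$, the fibers in $I$ of a set definable in $\cI_g$ have a bounded number of boundary points. So there is an integer $d$ with the following property. Each instance of $\varphi$ or $\psi$ has a set of at most $d$ points of $I$ such that, on each complementary interval, the truth of the instance at $x\in J$ depends only on $x+m\Gamma$.

Now take $n$ instances of each formula. The associated points cut $I$ into at most $4dn+1$ points and intervals. So the elements of $J$ realize at most $[\Gamma:m\Gamma](4dn+1)$ patterns of truth values on these $2n$ instances. A failure of dp-minimality witnessed by $\varphi$ and $\psi$ would give $n^2$ patterns, which is impossible for large $n$.
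\end{proof}

\section{Proof of the main results}\label{sec:proof}

It remains to pass from the interval $J$ to the groups $\Gamma$ and $\Z$.

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $g$ be as in Theorem \ref{thm:main}$(a)$. Let $\cR$ be the expansion of $(\R,+,<,0)$ by the basic relations of $\cI_g$. It is a reduct of $\Ran$, and so is o-minimal.

We claim that $\Gamma$ is the universe of an elementary substructure of $\cR$. Consider the two-sorted structure whose sorts are $(\Z,+,<,0,1)$ and $\cI_g$, with no relations between the sorts. Identify $\R$ with $\Z\times[0,1)$ by $(n,x)\mapsto n+x$. The ordering of $\R$ becomes the lexicographic ordering. Addition becomes addition with carry, which is $0$-definable by Lemma \ref{lem:basic}$(b)$. The remaining relations of $\cR$ are relations on $(\{0\}\times[0,1))\cup\{(1,0)\}$, and are also $0$-definable. So $\cR$ is $0$-definable in the two-sorted structure.

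Every formula of the two-sorted structure is equivalent to a Boolean combination of formulas each involving only one sort. Hence replacing $\cI_g$ by $\cJ_g$ gives an elementary substructure. In it, the formulas defining $\cR$ define the substructure of $\cR$ with universe $\Z+(\Gamma\cap[0,1))=\Gamma$. This proves the claim. In particular, the substructure of $\cR$ with universe $\Gamma$ is o-minimal.

Let $\iota$ be the restriction of $\iota_g$ to $\Gamma\cap(0,1)$. Since $K$ is real closed, $\theta$ maps $K\cap(0,1)$ onto $K$. Since $g(J)=K\cap I$, the map $\iota$ is an increasing bijection onto $K$. Each set $X\seq K^n$ definable in $K$ has the form $X'\cap K^n$, where $X'$ is $0$-definable in $\R_F$. Then $\iota^{-1}(X)=\iota_g^{-1}(X')\cap\Gamma^n$, which is the restriction to $\Gamma$ of a basic relation of $\cR$ by Lemma \ref{lem:basic}$(a,d)$. So the expansion in the theorem is a reduct of an o-minimal structure.
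\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Apply Theorem \ref{thm:div} with $\Gamma=\Q$, $F=\emptyset$, and $K$ the field of real algebraic numbers. Let $\oplus$ and $\otimes$ be the pullbacks of the field operations. The expansion is proper, since it is well known that a pure divisible ordered abelian group defines no infinite field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Let $\Gamma=\Z+\Z\alpha$, let $K$ be any countable elementary substructure of $\R_F$, and let $g$ be as in Theorem \ref{thm:main}$(b)$. The map $n\mapsto\{n\alpha\}$ is an isomorphism from $(\Z,+)$ to $J\setminus\{1\}$ under addition modulo $1$. For $n\neq0$, set $\iota(n)=\iota_g(\{n\alpha\})$. Then $\iota$ is injective, has dense image, and satisfies $(i)$.

By Lemma \ref{lem:basic}$(a,b,d)$, the map $n\mapsto\{n\alpha\}$ carries the structure in $(ii)$ to a structure with universe $J\setminus\{1\}$ whose relations are definable in $\cJ_g$. Since $\cJ_g$ is dp-minimal, so is this structure.
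\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part $(a)$. Every o-minimal ordered group is divisible \cite{PS}. Conversely, a nontrivial archimedean group is isomorphic to a subgroup of $\R$ containing $1$, so Theorem \ref{thm:div} applies.

Part $(b)$. There are $2^{\aleph_0}$ countable real closed subfields of $\R$. For each of them, Theorem \ref{thm:div} with $F=\emptyset$ gives an o-minimal expansion of $(\Q,+,<,0)$ defining a copy of that field on $\Q\cap(0,1)$. Suppose the expansions for $K_1$ and $K_2$ have a common o-minimal expansion. The structure it induces on $\Q\cap(0,1)$ is an o-minimal expansion of a copy of $K_1$, in which a copy of $K_2$ is definable. By \cite{OPP}, an infinite field definable in an o-minimal expansion of a real closed field is isomorphic to that field or to its algebraic closure. So $K_1\cong K_2$. An isomorphism between real closed subfields of $\R$ preserves the ordering and fixes $\Q$, and hence is the identity. Thus $K_1=K_2$.

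Part $(c)$. The structure in Theorem \ref{thm:Q} induces on $\Q\cap(0,1)$ an o-minimal expansion of a copy of the field of real algebraic numbers. The set $\Q\cap[0,1)$ is this interval together with one extra point, so it can be coded as a definable subset of the square of the interval. Addition modulo $1$ is then definable, and gives a group isomorphic to $\Q/\Z$.
\end{proof}

\end{document}
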